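# The critical pollution density for bootstrap percolation in three and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each site of $\mathbb Z^d$, $d\ge3$, is initially occupied with probability $p$ or permanently closed with probability $q$. For bootstrap percolation with threshold $d$, we determine up to a constant factor the value of $q$ at which the final density passes from $1$ to $0$. It is of order $p^d$ for the standard rule and of order $p^d/(\log p^{-1})^{d-1}$ for the modified rule. The method also shows that, for thresholds below $d$, the origin lies in an infinite occupied cluster with probability $1-O(q)$, uniformly in $p>0$.

## 1. Introduction

Each site of $\mathbb Z^d$ is independently *closed* with probability $q$, *initially occupied* with probability $p>0$, and empty otherwise. Sites that are not closed are *open*. Closed and occupied sites never change. Under the *standard rule* with threshold $r$, an open site becomes occupied once at least $r$ of its neighbours are occupied. Under the *modified rule*, it needs an occupied neighbour in at least $r$ of the $d$ coordinates.

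The *final density* is the probability that the origin is eventually occupied. Let $\mathrm{perc}_0$ be the event that the origin lies in an infinite connected set of eventually occupied sites. Write $\ell=\log p^{-1}$.

### Previous results

Gravner and McDonald [7] introduced the model. They showed that for the standard rule with $d=r=2$ the transition occurs at $q\asymp p^2$.

For $d=r=3$, Gravner, Holroyd and Sivakoff [10] proved that the final density tends to $1$ under both rules if $q=o(p^3/\ell^3)$. They proved that it tends to $0$ if $q>Cp^3$ (modified rule) or $q>Cp^2$ (standard rule). Ding, Yang and Zhuang [4, Theorem 1.4] then showed that it tends to $0$ under both rules when $r=d\ge2$ and $q\ge Cp^d$.

For the modified rule with $d=r=2$, Gravner, Holroyd, Lee and Sivakoff [9] placed the transition between $p^2/(\ell(\log\ell)^4)$ and $Cp^2/\ell$.

Morris [12, Conjecture 4.6] conjectured that for $r<d$ a small density of closed sites cannot prevent percolation, however small $p$ is. Gravner and Holroyd [8] proved this for $r=2$.

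It is reported in [4, §1.2] that Gravner, Hartarsky, Holroyd, Sivakoff and Szabó were preparing proofs of three statements: the bound $Cp^d$, Morris's conjecture, and the scaling $p^{d+o(1)}$ for $r=d$. I have not seen that work.

### New results

**Theorem 1.** Let $r=d\ge3$ and put
$$\kappa(p)=\begin{cases}p^d&\text{for the standard rule},\\ p^d/\ell^{\,d-1}&\text{for the modified rule}.\end{cases}$$
There are constants $0<c_0<C_0$, depending only on $d$, such that the following hold as $p\to0$.

(i) If $q\le c_0\kappa(p)$, then $\mathbb P(\mathrm{perc}_0)\to1$.

(ii) If $q\ge C_0\kappa(p)$, then the final density tends to $0$, and $\mathbb P(\mathrm{perc}_0)=0$ for small $p$.

| Model | Previous window for the transition | Theorem 1 |
|---|---|---|
| $d=3$, modified | $p^3/\ell^3$ to $p^3$ [10] | $\Theta(p^3/\ell^2)$ |
| $d=3$, standard | $p^3/\ell^3$ to $p^3$ [10, 4] | $\Theta(p^3)$ |
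| $d\ge4$, modified | at most $Cp^d$ [4] | $\Theta(p^d/\ell^{d-1})$ |
| $d\ge4$, standard | at most $Cp^d$ [4] | $\Theta(p^d)$ |

Part (i) is new for both rules, and part (ii) is new for the modified rule. In particular, both halves of the main theorem of [10] are improved until they meet. The result is also sharper than the announced scaling $p^{d+o(1)}$. Part (ii) for the standard rule is the theorem of [4], and is included because our proof covers it with little extra work. We do not address the remaining $\log\ell$ gap for $d=2$.

The method also gives Morris's conjecture in a quantitative form. In view of the announcement above, I claim no priority for the conjecture itself.

**Theorem 2.** Let $d\ge3$ and $1\le r\le d-1$. Under either rule, $\mathbb P(\mathrm{perc}_0)\ge1-Cq$ for every $p>0$, where $C$ depends only on $d$.

### Method and credits

The main new tool is Proposition 4. It says that a set which avoids a random set of seeds, and in which one can steer except near sparse defects, is confined to a small hull around those defects. The density of the seeds is irrelevant. Sections 4–6 apply this to the set of blocks containing an open site that is never occupied. Section 7 proves Theorem 1(ii).

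The hull in Section 2 is built with the multiscale barrier method for subcritical automata [2, 3]; see also [11]. It uses an island decomposition in the style of [5, 6]. The induction on dimension in Section 3 is inspired by Schonmann [13], and sprinkling for nucleation is used as in [8]. Lemma 7 is related to the elimination of closed sites in [9]. Section 7 uses the threshold-two comparison of [10] and a higher-dimensional form of the "chimneys" of [9]. Apart from elementary planar duality, everything we need is proved below.

### Conventions

Distances and diameters refer to the sup norm $|\cdot|$ unless stated otherwise. $B(X,t)$ is the set of sites within distance $t$ of $X$. We write $[d]=\{1,\dots,d\}$, and $\sigma$ always denotes an element of $\{\pm1\}^d$. A *run* is a set of consecutive sites on an axis-parallel line. Constants $C$ may change from line to line, and depend only on $d$ unless indicated. Fix
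$$K=(d+2)^2,\qquad \rho=3K^2.$$

The *$\rho$-components* of a set are its components when sites within distance $\rho$ are declared adjacent. A random field is *$\rho$-dependent* if its restrictions to any two sets at distance greater than $\rho$ are independent. A function of $n$ is *rapidly decreasing* if it is $O(n^{-a})$ for every $a$.

Given a $\rho$-dependent field, call a family of events $\mathcal B(x,n)$, $x\in\mathbb Z^d$, $n\ge1$, *rare* if

- $\sup_x\mathbb P(\mathcal B(x,n))$ is rapidly decreasing, and
- $\mathcal B(x,n)$ is determined by the field on $B(x,C'n)$, for some constant $C'$.

A site $x$ is *$n$-calm* for the family if $\mathcal B(x,m)$ fails for all $m\ge n$. By Borel–Cantelli, almost surely every site is $n$-calm for some $n$.

## 2. Sparse defects have a sparse hull

Let $\mathcal L$ be a finite family of linear functionals on $\mathbb R^d$. Call $D\subset\mathbb Z^d$ *$\mathcal L$-stable* if for every $x\notin D$ there is $\lambda\in\mathcal L$ such that no $y\in D\cap B(x,\rho)$ has $\lambda(y-x)\ge1$. Intersections and increasing unions of stable sets are stable. Let $\langle E\rangle_{\mathcal L}$ be the smallest stable set containing $E$.

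We use only the family $\mathcal L_*=\{v\mapsto\langle\sigma,v\rangle:\sigma\in\{\pm1\}^d\}$ and, for each $\sigma$, the family $\mathcal L_\sigma=\{\lambda_0,\dots,\lambda_d\}$ given by
$$\lambda_0(v)=\langle\sigma,v\rangle,\qquad \lambda_k(v)=\langle\sigma,v\rangle-(d+1)\sigma_kv_k\quad(k\in[d]).$$
For each of these families, the set $\{v:\lambda(v)\le1\text{ for all }\lambda\in\mathcal L\}$ is bounded. For $\mathcal L_\sigma$ this holds because the functionals span the dual space and sum to zero.

**Lemma 3.** There are $\varepsilon_0>0$ and a rapidly decreasing function $\psi$, depending only on $d$, with the following property. Let $E\subset\mathbb Z^d$ be $\rho$-dependent, with $\mathbb P(x\in E)\le\varepsilon\le\varepsilon_0$ for all $x$. Then there is a set $G$ determined by $E$, its *hull*, such that:

(a) Almost surely $B(\langle E\rangle_{\mathcal L},\rho)\subset G$ for each of the above families $\mathcal L$.

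(b) For all $x$ and $n\ge0$, the probability that $x$ lies in a $\rho$-component of $G$ of diameter at least $n$ is at most $\varepsilon\psi(n)$.

(c) There is a rare family $\mathcal B_1$, determined by $E$, such that if $x$ is $n$-calm, then $n\ge\rho$ and every $\rho$-component of $G$ meeting $B(x,\rho)$ lies in $B(x,n-\rho)$.

*Proof.* Choose $b\ge2$ so that all our functionals are $(b-1)$-Lipschitz. Choose $A\ge2$ so that, for each family,
$$\{v:\lambda(v)\le b+1\text{ for all }\lambda\in\mathcal L\}\subset[-A,A]^d.$$
Put $s_k=\Lambda^{(k+1)^2}$ for $k\ge0$, so that $s_{k+1}/s_k=\Lambda^{2k+3}$. All comparisons of scales below hold once the integer $\Lambda$ is large in terms of $A$, $b$ and $\rho$.

**Islands.** Put $E_0=E$ and
$$E_{k+1}=\{x\in E_k:\ s_k<|x-y|\le s_{k+1}/10\text{ for some }y\in E_k\},\qquad F_k=E_k\setminus E_{k+1}.$$
Two points of $F_k$ are at distance either at most $s_k$ or more than $s_{k+1}/10$. So $F_k$ splits into *$k$-islands* of diameter at most $s_k$, at mutual distances greater than $s_{k+1}/10$.

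By induction, the event $\{x\in E_k\}$ is determined by $E\cap B(x,s_k/5)$. Two such events at distance greater than $s_k$ are therefore independent. Hence $\pi_k=\sup_x\mathbb P(x\in E_k)$ satisfies $\pi_{k+1}\le s_{k+1}^d\pi_k^2$, and
$$\pi_k\le(C_1\varepsilon)^{2^k},\qquad C_1=\prod_{i\ge1}s_i^{d2^{-i}}<\infty.\tag{1}$$
Take $\varepsilon_0=1/(2C_1)$. Then $E=\bigcup_kF_k$ almost surely. Define
$$G_k=\bigcup_{i<k}B(F_i,2As_i),\qquad G=\bigcup_kG_k.$$

**Proof of (b) and (c).** We first show by induction that the $\rho$-components of $G_k$ have diameter at most $s_k/100$. Let $I$ be a $k$-island. The components of $G_k$ within distance $\rho$ of $B(I,2As_k)$ lie in $B(I,(2A+1)s_k)$. This set is more than $\rho$ away from the $2As_k$-neighbourhood of every other $k$-island. So a component of $G_{k+1}$ is either a component of $G_k$, or has diameter at most $(4A+3)s_k\le s_{k+1}/100$.

For $s_k\le n<s_{k+1}$, let $\mathcal B_1(x,n)$ be the event that $E_k$ meets $B(x,3As_k)$. For $n<s_0$, let it be the sure event. These events are determined by $E\cap B(x,4An)$.

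Suppose $x$ is $n$-calm, with $s_k\le n<s_{k+1}$. Then $G$ and $G_k$ agree on $B(x,s_k)$, and the diameter bound gives the conclusion of (c). Moreover, by (1),
$$\mathbb P(x\text{ is not }n\text{-calm})\le2C_1\varepsilon\sum_{i\ge k}(7As_i)^d\,2^{-2^i}.$$
Since $\log s_{k+1}=O(k^2)$, this is $\varepsilon$ times a rapidly decreasing function of $n$. So the family is rare. The same sum with $k=0$ bounds $\mathbb P(x\in G)$. These two bounds give (b).

**Proof of (a).** Fix $\mathcal L$ and let $D_k=\langle F_0\cup\dots\cup F_{k-1}\rangle_{\mathcal L}$. Almost surely $\langle E\rangle_{\mathcal L}=\bigcup_kD_k$, so it suffices to prove
$$D_k\subset\bigcup_{i<k}B(F_i,As_i).\tag{2}$$
This holds for $k=0$, where both sides are empty. Assume it for $k$. Choose a point $a_J$ in every island $J$, and fix a $k$-island $I$ and $\lambda\in\mathcal L$. We bend a level set of $\lambda$ so that it avoids $D_k$.

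Put $f_k(y)=\lambda(y-a_I)-bs_k$ and $h_i=3Abs_i$. For $i=k-1,\dots,0$ define
$$f_i(y)=f_{i+1}(y)-2h_i\sum_J\Bigl(1-\frac{30|y-a_J|}{s_{i+1}}\Bigr)_+,$$
where the sum is over the $i$-islands $J$ with $|f_{i+1}(a_J)|\le h_i$. The balls of radius $s_{i+1}/30$ about the points $a_J$ of distinct $i$-islands are disjoint. Hence $|f_i(a_J)|\ge h_i$ for every $i$-island $J$, and $f_i-f_{i+1}$ is $(60h_i/s_{i+1})$-Lipschitz.

Let $f=f_0$. For large $\Lambda$, the function $f-f_k$ is $1/(2\rho)$-Lipschitz, and $0\le f_i-f\le s_i$ for all $i\le k$. In particular $f$ is $b$-Lipschitz. For an $i$-island $J$ with $i<k$, on $B(J,As_i)$ we have
$$|f|\ge h_i-s_i-b(A+1)s_i>2b\rho.$$
So $|f|>2b\rho$ on $D_k$.

We claim that $X=D_k\cup\{f<0\}$ is stable. Let $x\notin X$. If $f\ge0$ on $B(x,\rho)$, then $X$ agrees there with the stable set $D_k$. Otherwise $0\le f(x)<b\rho$, so $|f|<2b\rho$ on $B(x,\rho)$ and this ball misses $D_k$. Any $y\in B(x,\rho)$ with $\lambda(y-x)\ge1$ then has $f(y)\ge f(x)+\frac12$, so $y\notin X$. This proves the claim.

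Let $P_I$ be the intersection of the sets $\{f<0\}$ over $\lambda\in\mathcal L$. Then $D_k\cup P_I$ is stable. Since $f_k-s_k\le f\le f_k$, we have $I\subset P_I\subset B(a_I,As_k)$. The sets $P_I$ for different $k$-islands are more than $2\rho$ apart, so $D_k\cup\bigcup_IP_I$ is stable. It therefore contains $D_{k+1}$, which proves (2). ∎

## 3. A growth criterion

For $j\in[d]$, a *$(\sigma,j)$-step* is a vector $v\in\mathbb Z^d$ with
$$\sigma_iv_i\ge0\ \ (i\ne j),\qquad\sum_{i\ne j}|v_i|=K,\qquad|v_j|\le1.$$
A site $x$ of a set $W$ is *mobile* if for every $\sigma$ and $j$ there is a $(\sigma,j)$-step $v$ with $x+v\in W$.

**Proposition 4.** Let $E$ and $G$ be as in Lemma 3. Let $S$ be a Bernoulli random subset of $\mathbb Z^d$ of any positive density, independent of $E$. Let $W$ be a random set, depending arbitrarily on everything, such that

- $W\cap S=\emptyset$, and
- every site of $W$ within distance $K^2$ of $\mathbb Z^d\setminus E$ is mobile.

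Then $W\subset G$ almost surely.

*Proof.* Write $W^\circ=W\setminus G$, and work on the almost sure event in Lemma 3(a). Define the convex cone
$$\mathcal C_{\sigma,j}=\Bigl\{v:\ \sigma_iv_i\ge0\ (i\ne j),\quad\sigma_jv_j\ge-\tfrac12\sum_{i\ne j}\sigma_iv_i\Bigr\}.$$

**Step 1: steering.** *Let $x\in W\setminus E$. For all $\sigma$, $j$ and $\lambda\in\mathcal L_\sigma$, there is $u\in\mathcal C_{\sigma,j}$ with $x+u\in W$, $|u|\le\rho$, $\lambda_0(u)\ge1$ and $\lambda(u)\ge1$.*

We may assume that $\sigma=(1,\dots,1)$ and $\lambda=\lambda_k$ with $k\in[d]$. Take a $(\sigma,j)$-step $v$ from $x$ into $W$. If $v_k\le d+1$, put $u=v$. Then $\lambda_0(u)\ge K-1$ and $\lambda_k(u)\ge K-1-(d+1)^2\ge1$.

Otherwise $k\ne j$. Follow $v$ by $d+1$ successive $(\sigma,k)$-steps in $W$. They exist because we stay within distance $K^2$ of $x$. The total displacement $u$ has $0\le u_k\le K+d+1$ and $\lambda_0(u)\ge(d+2)(K-1)$. Hence
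$$\lambda_k(u)\ge K-(d+2)-(d+1)^2\ge1.$$
In both cases $u_i\ge0$ for $i\ne j$, $u_j\ge-1$ and $\lambda_0(u)\ge1$. So $u\in\mathcal C_{\sigma,j}$.

**Step 2: crossing the hull.** *Let $x\in W^\circ$ be $n$-calm for $\mathcal B_1$. For all $\sigma$ and $j$, there is $v\in\mathcal C_{\sigma,j}\setminus\mathbb Ze_j$ with $x+v\in W^\circ$ and $|v|\le n$.*

Let $D=\langle E\rangle_{\mathcal L_\sigma}$. Take a $(\sigma,j)$-step from $x$ to $x_1\in W$. Since $x\notin G$, Lemma 3(a) gives $x_1\notin D$.

Suppose $x_t\in W\setminus D$. By stability there is $\lambda\in\mathcal L_\sigma$ such that no $y\in D\cap B(x_t,\rho)$ has $\lambda(y-x_t)\ge1$. Step 1 with this $\lambda$ gives $x_{t+1}\in W\setminus D$.

The resulting sequence has increments in $\mathcal C_{\sigma,j}$ of length at most $\rho$, and $\lambda_0(x_t)\to\infty$. By Lemma 3(c) it has a first term $x_t$ outside $G$, with $t\ge1$, and $|x_t-x|\le n$. The vector $v=x_t-x$ lies in the cone. The first step ensures that $\sum_{i\ne j}\sigma_iv_i\ge K$, so $v\notin\mathbb Ze_j$.

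**Step 3: leaving coordinate subspaces.** For $I\subset[d]$, an *$(I,\sigma)$-move* from $x$ is a vector $v$ such that $x+v\in W^\circ$ and $\sigma_iv_i\ge0$ for all $i\notin I$, with at least one of these inequalities strict.

Enlarging the probability space, write $S=S_2\cup\dots\cup S_d$, where the $S_k$ are Bernoulli sets of positive density, independent of each other and of $E$. We prove the following for $k=1,\dots,d$.

> **Claim $k$.** There is a rare family $\mathcal B_k$ for the field $(E,S_2,\dots,S_k)$ with these properties. A site that is $n$-calm for $\mathcal B_k$ is $n$-calm for $\mathcal B_1$. If it also lies in $W^\circ$, it has an $(I,\sigma)$-move of length at most $n$ for every $\sigma$ and every $I$ with $1\le|I|\le k$.

No $([d],\sigma)$-move exists, so Claim $d$ gives $W^\circ=\emptyset$ almost surely, as required. Claim 1 follows from Step 2. Let $k\ge2$ and assume Claim $k-1$.

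*Construction of $\mathcal B_k$.* Put $h(t)=\lfloor t^{1/(2d+2)}\rfloor$. Choose an integer $R\ge(4d)^{2d+2}$ so large that
$$\sum_{|y|>R}\ \sum_{m\ge h(|y|)}\ \sup_x\mathbb P(\mathcal B_{k-1}(x,m))\le\tfrac12.$$
Call a site $o$ an *$n$-centre* if $B(o,R)\subset S_k$, and $\mathcal B_{k-1}(y,m)$ fails whenever
$$R<|y-o|\le\sqrt n\quad\text{and}\quad h(|y-o|)\le m\le\sqrt n.$$
Since $S_k$ is independent of $\mathcal B_{k-1}$, this event has probability at least some $\alpha>0$ that does not depend on $o$ or $n$. It is determined within distance $O(\sqrt n)$ of $o$.

Let $\mathcal B_k(x,n)$ be the event that at least one of the following occurs:

1. $\mathcal B_{k-1}(y,m)$ holds for some $y\in B(x,n)$ and $h(\sqrt n)\le m\le n$.
2. For some $i\in[d]$, the segment $\{x+te_i:0\le t\le n/4\}$ contains no $n$-centre.

The first event has rapidly decreasing probability by a union bound. So does the second, because each segment contains of order $\sqrt n$ independent candidates. Both are determined within distance $O(n)$ of $x$. So $\mathcal B_k$ is rare.

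Suppose $x$ is $n$-calm for $\mathcal B_k$. Since event 1 fails at every scale $n'\ge n$, every $y\in B(x,n)$ is $h(\sqrt n)$-calm for $\mathcal B_{k-1}$. In particular $x$ is $n$-calm for $\mathcal B_{k-1}$, so only the case $|I|=k$ remains. Combining this with the definition of a centre, for any $n$-centre $o$ we get:
$$\text{every }y\in B(x,n)\text{ with }|y-o|>R\text{ is }h(|y-o|)\text{-calm for }\mathcal B_{k-1}.\tag{3}$$

*Construction of the move.* Let $x\in W^\circ$ and $|I|=k$, and put $H=\{y:y_i=x_i\text{ for all }i\notin I\}$. Choose an $n$-centre $o\in H$ with $\|o-x\|_2\le n/4$. Let $w$ be a point of $W^\circ\cap H$ nearest to $o$ in the Euclidean norm, and put $u=o-w$.

We have $|u|\le n/4$ and $|w-x|\le n/2$. Also $|u|>R$, because $W\cap S=\emptyset$. Put $h=h(|u|)$ and $\beta=4dh$. By (3), $w$ is $h$-calm for $\mathcal B_{k-1}$. By the choice of $R$, we have $|u|\ge\beta^{k+1}$.

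List $I$ so that $|u_{i_1}|\ge\dots\ge|u_{i_k}|$. Let $g$ be the largest index with
$$|u_{i_g}|\ge\beta^{k+2-g};$$
the index $1$ qualifies. Define a sign vector $\tau$ by $\tau_i=\sigma_i$ for $i\notin I$ and $\tau_iu_i\ge0$ for $i\in I$. Choose $v$ with $w+v\in W^\circ$ and $|v|\le h$ as follows.

- If $g<k$, take an $(\{i_{g+1},\dots,i_k\},\tau)$-move from $w$, using Claim $k-1$.
- If $g=k$, take $v\in\mathcal C_{\tau,i_k}\setminus\mathbb Ze_{i_k}$, using Step 2.

In both cases $\sigma_iv_i\ge0$ for $i\notin I$. Suppose all these coordinates vanish, so that $w+v\in H$. If $g<k$, then $\tau_iv_i\ge0$ for $i=i_1,\dots,i_g$, with one strict inequality, so
$$\langle u,v\rangle\ge\beta^{k+2-g}-dh\,\beta^{k+1-g}\ge\beta^2/2.$$
If $g=k$, the cone condition gives
$$\langle u,v\rangle\ge\tfrac12|u_{i_k}|\sum_{i\ne i_k}\tau_iv_i\ge\beta^2/2.$$
Either way,
$$\|u-v\|_2^2\le\|u\|_2^2-\beta^2+dh^2<\|u\|_2^2,$$
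which contradicts the choice of $w$.

Hence $\sigma_iv_i>0$ for some $i\notin I$, and $w+v-x$ is an $(I,\sigma)$-move from $x$ of length at most $n$. ∎

## 4. Renormalization and the proof of Theorem 2

Call a site *vacant* if it is never occupied; closed sites are vacant. Let $U$ be the set of vacant open sites.

Declare each site *marked* with probability $p/2$ and *sprinkled* with probability $p/2$, all independently of each other and of the closed sites. An open site is initially occupied with conditional probability $p/(1-q)\ge p$. So we can arrange that every open site that is marked or sprinkled is initially occupied. Thus $U$ contains no marked or sprinkled site.

For $N\ge1$ define the *blocks* $Q_x=Nx+[0,N)^d$, and put
$$Q_x^*=\bigcup_{|y-x|\le K+2}Q_y,\qquad\Delta_M=\bigcup_{|x|\le M}Q_x,\qquad W=\{x:Q_x\cap U\ne\emptyset\}.$$

**Lemma 5.** There is $\varepsilon_1=\varepsilon_1(d)>0$ with the following property. Suppose that blocks are classified as good or bad so that:

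- **(R1)** Whether $Q_x$ is good is determined by the closed and marked sites in $Q_x^*$, and $\mathbb P(Q_x\text{ is bad})\le\varepsilon\le\varepsilon_1$.
- **(R2)** If $x\in W$ and all $Q_y$ with $|y-x|\le K$ are good, then $x$ is mobile.
- **(R3)** No closed site in a good block is at distance $1$ from another closed site.

Then $W$ is almost surely contained in a set $G$ that satisfies Lemma 3(b) with $C\varepsilon$ in place of $\varepsilon$. Moreover,
$$1-\mathbb P(\mathrm{perc}_0)\le q+C\varepsilon,\tag{4}$$
and for every $M\ge1$,
$$1-\mathbb P(\mathrm{perc}_0)\le q+\eta(M)+CM^dN^dq^2+\mathbb P(U\cap\Delta_M\ne\emptyset).\tag{5}$$
Here the function $\eta$ depends only on $d$, and $\eta(M)\to0$ as $M\to\infty$.

*Proof.* Let $E$ be the $(K^2+K)$-neighbourhood of $\{x:Q_x\text{ is bad}\}$. It is $\rho$-dependent, and $\mathbb P(x\in E)\le C\varepsilon$. Let $S$ be the set of $x$ for which every site of $Q_x$ is sprinkled. Proposition 4 gives $W\subset G$, where $G\supset E$ is the hull of $E$.

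Suppose $\mathrm{perc}_0$ fails. By planar duality, either the origin is vacant, or it is surrounded in $\mathbb Z^2\times\{0\}^{d-2}$ by a circuit of vacant sites with steps of sup norm $1$. The first event has probability at most $q+\mathbb P(0\in G)\le q+C\varepsilon$.

In the second case, (R3) shows that of any two consecutive sites of the circuit, at least one lies in a block indexed by $G$. So the indices in $G$ of the blocks met by the circuit lie in a single $\rho$-component. Let $x$ be such an index with $|x|$ maximal. The circuit lies in $\Delta_{|x|+1}$. It meets both coordinate axes of the plane, so the component has diameter at least $|x|-1$.

The probability that this happens with $|x|\ge M$ is at most
$$C\varepsilon\sum_{|x|\ge M}\psi\bigl((|x|-1)_+\bigr).$$
Taking $M=0$ gives (4). If $|x|<M$, then $\Delta_M$ contains either a site of $U$ or two closed sites at distance $1$. This gives (5). ∎

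**Proof of Theorem 2.** By monotonicity it suffices to treat the modified rule with $r=d-1$. Take $N=1$ and call a site good if it is open. Then (R1) holds with $\varepsilon=q$, and (R3) is vacuous.

A site $x\in U$ has at least two coordinates in which both neighbours are vacant. So for any $\sigma$ and $j$, some $x+\sigma_ie_i$ with $i\ne j$ is vacant. If $B(x,K)$ contains no closed site, repeating this $K$ times gives a $(\sigma,j)$-step into $U$. This is (R2).

Now (4) proves the theorem for $q\le\varepsilon_1$. Enlarging $C$ covers all $q$. ∎

## 5. Growth under the modified rule

In this section $r=d\ge3$, the rule is the modified one, and $q\le c_0p^d/\ell^{d-1}$ with $c_0\le1$. Take $N=\lceil12d\ell/p\rceil$. The rule gives:
$$\text{every }y\in U\text{ has a coordinate }i\text{ such that both }y\pm e_i\text{ are vacant.}\tag{6}$$

For a site $z$, let $a(z)$ be the least $a\ge1$ such that each of the $2d$ runs $\{z\pm te_i:1\le t\le a\}$ contains a marked site. It is a maximum of $2d$ geometric variables with parameter $p/2$, so
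$$\mathbb E\,e^{pa(z)/4}\le C.\tag{7}$$

For $J\subset[d]$, a *$J$-cycle* is a sequence of $m\ge2$ distinct closed sites $z^1,\dots,z^m$, with $z^{m+1}=z^1$, such that for some $\sigma$,
$$\sigma_i(z_i^{t+1}-z_i^t)\ge-a(z^t)\qquad\text{for all }i\in J\text{ and }1\le t\le m.$$
At the largest allowed $q$, a block contains of order $\ell$ closed sites. We show that those in its interior can obstruct growth only by forming a cycle, and that cycles are unlikely.

**Lemma 6.** Fix $M$, and let $g=|J|\ge2$. As $p\to0$, a cube of side $n\le MN$ contains a $J$-cycle with probability at most $C_Mc_0^2\ell^{2-g}+o(1)$, where $C_M$ depends only on $M$ and $d$.

*Proof.* The probability that two closed sites of the cube share a coordinate is at most $dq^2n^{2d-1}=o(1)$. So we count only cycles whose sites differ in every coordinate. Since $d\ge3$, axis-parallel lines through two different such sites are disjoint. The variables $a(z^t)$ are then independent, and independent of the closed sites.

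Fix $\sigma$, $m$ and values $a_t$ for $a(z^t)$, and put $T=\sum_ta_t\ge m$. For $i\in J$, the $m$ integers $\sigma_i(z_i^{t+1}-z_i^t)+a_t$ are nonnegative and sum to $T$. With $\theta=p/(8d)$, the number of choices for the $i$th coordinates is therefore at most
$$n\binom{T+m-1}{m-1}\le n\,\theta^{1-m}(1+\theta)^{T+m-1}\le n\,\theta^{1-m}e^{2\theta T}.$$
For $i\notin J$ there are at most $n^m$ choices.

Since $2g\theta\le p/4$, we can sum over the $a_t$ using (7). The expected number of cycles of length $m$ is at most
$$2^d(n\theta)^g\bigl(Cqn^{d-g}\theta^{-g}\bigr)^m\le C_M\ell^g\bigl(C_Mc_0\ell^{1-g}\bigr)^m.$$
Summing over $m\ge2$ proves the lemma. ∎

Call a block $Q$ *good* if:

- **(M1)** Every run of $\lfloor N/3\rfloor$ sites in $Q$ contains a marked site.
- **(M2)** Every closed site $z\in B(Q,1)$ satisfies $B(z,a(z))\subset Q$.
- **(M3)** $Q$ contains no $J$-cycle with $|J|=d-1$.

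Goodness is determined by the closed and marked sites in $B(Q,1)$. Condition (M1) fails with probability at most $CN^dp^{2d}=o(1)$. By (7), condition (M2) fails with probability at most
$$q\sum_{z\in B(Q,1)}\mathbb P\bigl(a(z)\ge\operatorname{dist}(z,Q^c)\bigr)\le CqN^{d-1}/p\le Cc_0.$$
By Lemma 6, condition (M3) fails with probability at most $Cc_0^2\ell^{3-d}+o(1)$.

As $d\ge3$, condition (R1) holds with $\varepsilon=\varepsilon_1$ once $c_0$ and then $p$ are small. Two closed sites at distance $1$ form a cycle, so (M2) and (M3) give (R3).

**Lemma 7.**

(a) If $Q_x$ is good and meets $U$, then for all $\sigma$ and $j$, some block $Q_{x+\sigma_ie_i}$ with $i\ne j$ meets $U$.

(b) If $V$ is a finite nearest-neighbour component of $U$, then the closed sites with a neighbour in $V$ contain a $[d]$-cycle.

*Proof.* We prove the two parts together.

In (a), assume by symmetry that $\sigma=(-1,\dots,-1)$ and $j=d$, and suppose that no $Q_{x-e_i}$ with $i<d$ meets $U$. Put $Q=Q_x$, $V=U\cap Q$ and $J=[d-1]$. In (b), put $Q=\mathbb Z^d$ and $J=[d]$.

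Call a closed site *active* if it has a neighbour in $V$. There are finitely many active sites, and they lie in $Q$, by (M2) in case (a). It suffices to find a $J$-cycle among them, since in case (a) this contradicts (M3). We use two facts about $y\in V$.

- A vacant neighbour of $y$ in $Q$ is either in $V$ or active.
- If $i\in J$ and $y-e_i$ is vacant, then $y-e_i\in Q$. In case (a), this holds because such a neighbour outside $Q$ is not in $U$ by assumption, and is not closed by (M2).

In case (a), call the $d$th direction vertical. We also have:

> (†) A box $\Omega'=\{y\in Q:y_i\le b_i\text{ for all }i\in[d]\}$ that has height at least $\lfloor N/3\rfloor$ and contains no active site is disjoint from $V$.

Indeed, otherwise choose $y\in V\cap\Omega'$ minimizing $y_1+\dots+y_{d-1}$. By the two facts, no $y-e_i$ with $i<d$ is vacant. By (6), both $y\pm e_d$ are vacant. Those of them that lie in $\Omega'$ belong to $V$ and are again minimizers. So a whole vertical line of $\Omega'$ lies in $V$, contradicting (M1).

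At least one active site exists. In case (a) this is (†) with $\Omega'=Q$. In case (b), apply (6) to a point of $V$ minimizing $\sum_iy_i$.

Let $z$ be any active site, and put
$$\Omega=\{y\in Q:y_i\le z_i+a(z)\text{ for all }i\in J\}.$$
We claim that $\Omega$ contains another active site. Choosing such a successor for each active site and iterating then produces a $J$-cycle.

Suppose instead that $z$ is the only active site in $\Omega$. In case (a), reflect the vertical coordinate if necessary so that at least $\lfloor N/3\rfloor$ layers of $Q$ lie below $z$. By (†), $V\cap\Omega$ has no point below the layer of $z$, so $y-e_d\in Q$ for every $y\in V\cap\Omega$.

Thus, in both cases, if $y\in V\cap\Omega$ and $i\in[d]$, then
$$y-e_i\text{ vacant}\quad\Longrightarrow\quad y-e_i\in(V\cap\Omega)\cup\{z\}.\tag{8}$$
By (6), some $y-e_i$ is vacant. Since $V$ is finite, repeated descent ends at $z$. Hence every $y\in V\cap\Omega$ satisfies $y\ge z$ coordinatewise.

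We have $B(z,a(z))\subset\Omega$, and $z$ is active. So $z+e_i\in V$ for some $i$. Suppose $y=z+te_i\in V$ with $1\le t<a(z)$. For $k\ne i$, the site $y-e_k$ is not $\ge z$, so by (8) it is not vacant. By (6), $y+e_i$ is vacant. It lies in $\Omega\setminus\{z\}$, so it belongs to $V$.

Therefore $z+te_i\in U$ for all $1\le t\le a(z)$. One of these sites is marked, which is a contradiction. ∎

**Proof of Theorem 1(i) for the modified rule.** Applying Lemma 7(a) $K$ times gives (R2), so Lemma 5 applies. Fix $M$.

Since $W\subset G$, except with probability $CM^d\psi(M)$ every component of $U$ meeting $\Delta_M$ lies in $\Delta_{2M}$. By Lemma 7(b), such a component forces a $[d]$-cycle in $\Delta_{2M+1}$. By Lemma 6 with $g=d\ge3$, this has probability $o(1)$.

Also $N^dq^2\to0$, so (5) gives
$$\limsup_{p\to0}\bigl(1-\mathbb P(\mathrm{perc}_0)\bigr)\le\eta(M)+CM^d\psi(M).$$
Let $M\to\infty$. ∎

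## 6. Growth under the standard rule

Now $r=d$, the rule is the standard one, and $q\le c_0p^d$. Every site of $U$ has at least $d+1$ vacant neighbours. Put
$$N=\lceil p^{-5/4}\rceil,\qquad L=\lceil\gamma/p\rceil,\qquad m=\lfloor N/(2L)\rfloor,$$
where $\gamma\ge1$ will be a large constant. The constants $C$ below do not depend on $\gamma$.

Fix $x$ and write $Q^*=Q_x^*$. Given a direction $j$, call $y_j$ the *height* of $y$, and let $\pi$ be the projection that deletes the $j$th coordinate.

For $z\in Q^*$, consider all runs of unmarked sites in $Q^*$ that have direction $j$ and contain a neighbour of $z$. Let $a_j(z)$ be the maximum of $|y_j-z_j|$ over the sites $y$ of these runs, or $0$ if there are none. Then
$$\mathbb P(a_j(z)\ge t)\le4d\,e^{-pt/2}\qquad(t\ge0).\tag{9}$$
These variables are independent for sites whose projections are pairwise at distance at least $3$.

A *ladder* in direction $j$ consists of the following data:

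- heights $t_1,\dots,t_m$ of $Q^*$, in arithmetic progression with difference $L$ or $-L$, divided into some number $k$ of nonempty consecutive groups;
- points $u^1,\dots,u^k\in\pi(Q^*)$, each coordinate of which is monotone in the index;
- closed sites $z^1,\dots,z^k\in Q^*$, with projections pairwise at distance at least $3$, such that $|\pi z^i-u^i|\le1$ and $|t-z_j^i|\le a_j(z^i)$ for every height $t$ in the $i$th group.

Call $Q_x$ *good* if the following hold for every direction $j$:

- **(S1)** Every run of $\lfloor N/4\rfloor$ sites in $Q^*$ contains a marked site.
- **(S2)** The projections of distinct closed sites of $Q^*$ are at distance at least $3$.
- **(S3)** There is no ladder.

**Lemma 8.** For suitable $\gamma$ and $c_0$, $\mathbb P(Q_x\text{ is bad})\to0$ as $p\to0$.

*Proof.* Condition (S1) fails with probability at most $CN^de^{-pN/8}\to0$. Condition (S2) fails with probability at most $CN^{d+1}q^2=O(p^{(3d-5)/4})\to0$.

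We bound the expected number of ladders. There are at most $CN2^m$ choices of the direction, the heights and the groups. The side $n$ of $Q^*$ satisfies $k\le m\le n\le CLm$. So each coordinate of the sequence $(u^i)$ can be chosen in at most
$$2\binom{n+k-1}{k}\le(CLm/k)^k\le(CL)^ke^m$$
ways. Given $(u^i)$, the projections $\pi z^i$ can be chosen in at most $C^k$ ways.

Suppose the $i$th group has $n_i$ heights and midpoint $\bar t$. The condition on $z^i$ reads
$$a_j(z^i)\ge|z_j^i-\bar t|+(n_i-1)L/2.$$
By (9), the sum of its probability over all values of $z_j^i$ is at most $Cp^{-1}e^{-\gamma(n_i-1)/4}$.

By independence, and since $\sum_in_i=m$, the expected number of ladders is at most
$$CN(2e^{d-1})^m\max_{1\le k\le m}\bigl(CqL^{d-1}/p\bigr)^ke^{-\gamma(m-k)/4}.$$
Choose $\gamma$ with $2e^{d-1}e^{-\gamma/4}\le\frac12$. Since $qL^{d-1}/p\le c_0(2\gamma)^{d-1}$, we can then choose $c_0$ so that $CqL^{d-1}/p\le e^{-\gamma/4}$. The bound becomes $CN2^{-m}$. This tends to $0$, because $m$ has order $p^{-1/4}$. ∎

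**Lemma 9.** If $Q_x$ is good and $x\in W$, then $x$ is mobile.

*Proof.* By symmetry take $\sigma=(-1,\dots,-1)$ and $j=d$, and call direction $d$ vertical.

Consider a maximal vertical run in $U$ that lies, together with its neighbours, in $Q^*$. Call an end $y$ of the run an *exit* if $y-e_i\in U$ for some $i<d$.

An end that is not an exit has at most $d$ neighbours in $U$, so it has a closed neighbour. If the run is a single site and not an exit, that site has at most $d-1$ neighbours in $U$, so it has two closed neighbours. Two distinct ends cannot share a closed neighbour, because a common neighbour would lie in the run. So if neither end were an exit, two distinct closed sites would be adjacent to the run, contradicting (S2). Thus at least one end is an exit.

Start at a point of $U\cap Q_x$, of height $h_0$, and walk in $U$ as follows. In the maximal vertical run of $U$ through the current site, *prefer* the bottom end if the current height is at least $h_0$, and the top end otherwise. Choose the preferred end if it is an exit. Otherwise choose the other end, and call the move *forced*. From the chosen exit $y$, go to a site $y-e_i\in U$ with $i<d$.

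Stop as soon as the height differs from $h_0$ by more than $N$, or the current block $Q_{x'}$ satisfies $\sum_{i<d}(x_i-x_i')=K$. Until then, (S1) shows that every run used has fewer than $N/4$ sites and lies with its neighbours in $Q^*$. So the walk is well defined. It stops, because each move decreases a horizontal coordinate by $1$. If the final height is within $N$ of $h_0$, then $x'-x$ is the required $(\sigma,d)$-step.

Suppose the final height exceeds $h_0+N$; the case below $h_0-N$ is symmetric. Put
$$t_s=h_0+\lceil N/4\rceil+sL\le h_0+N\qquad(1\le s\le m).$$
The first move that reaches a height at least $t_s$ starts above $h_0$ and goes up, so it is forced. Its run is unmarked, contains a site of height $t_s$, and has its bottom end adjacent to a closed site $z(s)$. Hence
$$|t_s-z(s)_d|\le a_d(z(s)).$$

Let $z^1=z(1)$. Let the first group consist of $t_1,\dots,t_s$, where $s$ is the last index with $z(s)=z^1$. Put $z^2=z(s+1)$, and continue in the same way. The displayed inequality holds at both ends of each group, and hence throughout it. The sites $z^i$ are distinct, so their projections are separated by (S2).

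Let $u^i$ be the projection of the run used for the first height of the $i$th group. These points are coordinatewise nonincreasing. We have found a ladder, contradicting (S3). ∎

**Proof of Theorem 1(i) for the standard rule.** Lemma 8 gives (R1) with $\varepsilon\to0$. Lemma 9 gives (R2), and (S2) gives (R3). Apply (4). ∎

## 7. Blocking: proof of Theorem 1(ii)

Let $r=d$. By monotonicity we may assume $q=C_0\kappa(p)$. Throughout, $p$ is small.

### Local growth

Put $\mu=d(2d)^d$. Under the unpolluted standard threshold-two rule, a set of at most $d$ sites generates at most $\mu$ sites. To see this, use the rectangles process [1]: start from singletons, and repeatedly replace two boxes at graph distance at most $2$ by their bounding box. The result is at most $d$ boxes, each with sides of fewer than $2d$ sites, and their union cannot grow.

Let $Y$ be the set obtained from the initially occupied sites by $\mu$ steps of this threshold-two rule, ignoring the pollution. Every site of $Y$ is within distance $\mu$ of an initially occupied site.

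Call $y$ *sparse* if $B(y,2\mu+1)$ contains at most $d$ initially occupied sites. In that case $Y$ agrees on $B(y,\mu+1)$ with the full threshold-two closure of those sites. Therefore:

- **(Y1)** A sparse site with two neighbours in $Y$ belongs to $Y$.
- **(Y2)** A self-avoiding path of $\mu+1$ sites that starts at a sparse site is not contained in $Y$.

### Frames

Let $\delta>0$ be a small constant. Put $L_1=\lfloor\delta/p\rfloor$ and, for $2\le i\le d$,
$$L_i=\begin{cases}\lfloor\delta/p\rfloor&\text{for the standard rule},\\ \lfloor\delta\ell/p\rfloor&\text{for the modified rule}.\end{cases}$$
Partition $\mathbb Z^d$ into *cells* $R_x=\prod_i\bigl(L_ix_i+[0,L_i)\bigr)$. Under either rule, $qL_1\cdots L_d\ge C_0\delta^d/2$.

We define a *$\sigma$-frame* for $x$ when $\sigma=(1,\dots,1)$; the other signs are obtained by reflection. For $w\in R_{x-\sigma}$, let $\Gamma$ be the smallest box containing $w$ and $R_{x+d\sigma}$. It contains $R_x$ and has $w$ as a corner. Its *far faces* are the $d$ faces that do not contain $w$.

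A frame is the union of the $d$ edges of $\Gamma$ at $w$ and a run $[z,w]$, subject to the following conditions:

- $z$ is closed.
- Under the standard rule, $z=w$. Under the modified rule, $z\in R_{x-\sigma-e_1}$ lies on the line $w+\mathbb Ze_1$.
- No initially occupied site is within distance $\mu+1$ of the frame.

Call $x$ *good* if it has a $\sigma$-frame for every $\sigma$, and all sites of the cells $R_y$ with $|y-x|\le d$ are sparse. This is determined by the cells within distance $d+1$ of $x$. So the set $E$ of bad indices is $\rho$-dependent.

**Lemma 10.** For suitable $\delta$ and $C_0$, and all small $p$, we have $\mathbb P(x\in E)\le\varepsilon_0$.

*Proof.* The sparseness condition fails with probability at most $CL_1\cdots L_d\,p^{d+1}\to0$.

Take $\sigma=(1,\dots,1)$. The cell in which $z$ must lie contains a closed site except with probability at most $e^{-C_0\delta^d/2}$. Condition on the closed sites, and choose such a $z$. The open sites are now initially occupied independently, each with probability at most $2p$.

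Under the standard rule, the $(\mu+1)$-neighbourhood of the edges at $w=z$ has at most $C\delta/p$ sites. So we obtain a frame except with probability $C\delta$.

Under the modified rule, the same bound applies to the neighbourhood of the run from $z$ in direction $e_1$ to the far face. This run does not depend on the choice of $w$. On it, choose at least $L_1/(2\mu+3)$ candidates $w\in R_{x-\sigma}$, spaced $2\mu+3$ apart.

For different candidates, the $(\mu+1)$-neighbourhoods of the other $d-1$ edges are disjoint. Each has at most $C\delta\ell/p$ sites. So, for small $\delta$, each is free of initially occupied sites with probability at least
$$(1-2p)^{C\delta\ell/p}\ge p^{4C\delta}\ge p^{1/2}.$$
All candidates fail with probability at most $\exp(-p^{1/2}L_1/(2\mu+3))\to0$.

In total,
$$\mathbb P(x\in E)\le2^d\bigl(C\delta+e^{-C_0\delta^d/2}\bigr)+o(1).$$
Choose $\delta$ small, and then $C_0$ large. ∎

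Let $T(x)\in\{1,2,\dots,\infty\}$ be the first time at which a site of $R_x\setminus Y$ is occupied.

**Lemma 11.** If $x$ is good and $T(x)<\infty$, then for every $\sigma$ there is $v$ with $|v|\le d$, $\langle\sigma,v\rangle\ge1$ and $T(x+v)<T(x)$.

*Proof.* Take $\sigma=(1,\dots,1)$ and a frame, and put $\Gamma'=\Gamma\cup[z,w]$. Let $t\le T(x)$ be the first time at which a site of $\Gamma'\setminus Y$ is occupied, and let $y$ be any such site. At time $t-1$, all occupied sites of $\Gamma'$ lie in $Y$. We show that $y$ is on a far face. Suppose it is not.

If $y$ is not on the frame, then $y\in\Gamma$ and $y_i>w_i$ for at least two indices $i$. In these coordinates both neighbours of $y$ lie in $\Gamma$, and in total at most $d-2$ neighbours of $y$ lie outside $\Gamma$. Under either rule, $y$ therefore has two occupied neighbours in $\Gamma$ at time $t-1$. They lie in $Y$, so $y\in Y$ by (Y1). This is a contradiction.

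If $y$ is on the frame, then $y\ne z$, since $z$ is closed. No neighbour of $y$ is in $Y$, so none of its neighbours in $\Gamma'$ is occupied at time $t-1$. There is a coordinate in which both neighbours of $y$ lie on the frame, which prevents occupation under the modified rule. Under the standard rule $y\ne w$, so only $d-1$ neighbours of $y$ lie outside $\Gamma$. This again prevents occupation.

So every such $y$ is on a far face. It then lies in a cell $R_{x+v}$ with $v\in[-1,d]^d$ and some $v_i=d$. Thus $\langle\sigma,v\rangle\ge1$. No such $y$ lies in $R_x$, so $T(x+v)\le t<T(x)$. ∎

Let $G$ be the hull of $E$. By Lemma 11 and induction on $T(x)$, almost surely
$$\{x:T(x)<\infty\}\subset\langle E\rangle_{\mathcal L_*}\subset G.\tag{10}$$

**No infinite cluster.** Suppose there is an infinite self-avoiding path of eventually occupied sites. By (Y2), among any $\mu+1$ consecutive sites of the path, one is not sparse or is outside $Y$. By (10), and since $E\subset G$, its cell is indexed by $G$. The sides of a cell exceed $\mu+1$, so these indices lie in a single infinite $\rho$-component of $G$. By Lemma 3(b), this has probability $0$.

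**Vanishing density.** Fix $M$. With probability $1-o(1)$, the origin is not in $Y$ and all sites of the cells $R_x$ with $|x|\le M$ are sparse. Suppose this holds and the origin is eventually occupied.

By (Y1), a sparse occupied site outside $Y$ has a neighbour outside $Y$ that was occupied earlier. Follow such neighbours back from the origin. The occupation times decrease, so we must reach a site that is not sparse. By (10), all cells along this path are indexed by $G$. So $0$ lies in a $\rho$-component of $G$ of diameter at least $M$.

The final density is therefore at most $\varepsilon_0\psi(M)+o(1)$. Letting $p\to0$ and then $M\to\infty$ completes the proof of Theorem 1. ∎
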